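\documentclass[10pt,a4paper,onecolumn]{IEEEtran}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{List estimation with arbitrary accuracy for the Gaussian component of a semiparametric two-component mixture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a mixture on $\R^d$ in which a proportion $\lambda\le1/2$ of the data is Gaussian with identity covariance and unknown mean, while the other component is arbitrary. The mean is not identifiable, so one asks for a list of candidates, one of which lies within $\eps$ of it. Let $m=\log^2(2/\lambda)/\eps^2$. Chen, Compton, Kane and Li showed that a list of size $e^{O(m)}$ suffices, but their algorithm needs $d^{O(m)}+\exp\exp(\tilde O(m))$ observations and operations. We remove the doubly exponential term. For every $\eps\le\sqrt{\log(2/\lambda)}$, we compute a list of size $e^{O(m)}$ with $(2+d/m)^{O(m)}$ observations and operations, even if the non-Gaussian observations are chosen by an adversary. The method evaluates the dual of a Hellinger projection against a signed measure, the difference between the data and a multiple of a Gaussian. This gives a weight function from which the candidates are obtained by random probing, with no exhaustive search. A statistical query lower bound of the form $(2+d/m)^{\Omega(m)}$ shows that the exponent has the right order in that model.
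\end{abstract}

\section*{Introduction}
Consider observations in $\R^d$ with distribution
\begin{equation}
P_T=\lambda\,\mathcal N(\theta^*,I_d)+(1-\lambda)P_0,
\label{eq:model}
\end{equation}
where $\theta^*$ is to be estimated and nothing is known about the probability measure $P_0$. This model describes a signal hidden in a background, a cluster among other clusters, or a reliable source among unreliable ones. When $\lambda$ is close to one, $\theta^*$ can be estimated in polynomial time up to an error of order $1-\lambda$, see \cite{DKKLMS,DKPP}. We are interested in the case $\lambda\le1/2$. Then $P_0$ may contain a second Gaussian with the same weight, and no single estimate can succeed. The usual remedy is to return a list and to require that one of its points be close to $\theta^*$ \cite{BBV,CSV}.

Most existing methods look for lists of size about $1/\lambda$. The algorithm of \cite{CSV} runs in polynomial time and has error $\tilde O(\lambda^{-1/2})$. Higher moments are used in \cite{DKS18,KSS} to bring the error down to a power of $\log(1/\lambda)$ in quasi-polynomial time. Lists of size polynomial in $1/\lambda$ cannot have error of smaller order than $\sqrt{\log(1/\lambda)}$ \cite{DKS18}. Thus none of these methods reaches a prescribed small accuracy. Other recent work restricts the contamination \cite{DKP26,WCG}, or studies confidence sets when the proportion is unknown \cite{DGKL}.

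Chen, Compton, Kane and Li \cite{CCKL} showed that any accuracy $\eps$ can be reached with a longer list whose size does not depend on $d$. Write
\begin{equation}
\ell=\log(2/\lambda),\qquad m=\ell^2/\eps^2 .
\label{eq:m}
\end{equation}
Their list has $e^{O(m)}$ points. Their algorithm, which is to our knowledge the best available, has sample size and running time
\begin{equation}
d^{O(m)}+\exp\exp\big(\tilde O(m)\big).
\label{eq:old}
\end{equation}
The second term is exponential in the size of the list. Even for $\eps=1$, it exceeds the exponential of any fixed power of $1/\lambda$ as $\lambda\to0$. This leaves open whether high accuracy can be obtained at a singly exponential cost in $m$, and in particular in quasi-polynomial time when $\eps$ is fixed.

We answer this question by replacing (\ref{eq:old}) with
\[
(2+d/m)^{O(m)} .
\]
For fixed $\eps$ and $d\ge2$, this is at most $d^{O(\log^2(1/\lambda))}$. For $d=O(m)$, it is $e^{O(m)}$. We also prove a lower bound of the same form for statistical query algorithms.

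Our starting point is an idea of Al Mohamad and Boumahdaf \cite{AB}. They subtract the parametric component from the data, impose linear constraints on the remainder, and evaluate the Fenchel dual of a $\varphi$-divergence \cite{BK} against the resulting signed measure. Positivity of the remainder is replaced by positivity of one of its moment matrices, which is easy to check. In their setting the constraints express prior information about $P_0$. We have no such information, and an arbitrary $P_0$ can make the moment matrix positive for a large set of wrong parameters. We therefore apply the idea a second time with the roles exchanged, subtracting the data from four times a reference Gaussian. The dual variables provide a weight function $f$ under which this second moment matrix is nearly positive too. Adding the two matrices eliminates the data. What remains is a relation between $f$ and $\theta^*$, which says that $f$ almost vanishes beyond a hyperplane. The gradient of a smoothed version of $f$ at a random point then gives the normal to this hyperplane with probability $e^{-O(m)}$.

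Several ingredients have antecedents. Downweighting by squares of polynomials is the principle of the filters of \cite{DKS18,GSSV,KSTV}. Here it matters that the data and the reference are weighted by the same function, and that a constant fraction of the reference may be lost. Rounding by a Gaussian vector which is favourable with small probability appears in \cite{BKS}, and our change of measure is the one used to prove the dual Sudakov inequality \cite{LT}. Our gradient estimate is a weak form of one in \cite{BL}. The pruning rule is a variant of the list reduction of \cite{DKS18}, and the lower bound follows the hidden direction method of \cite{DKS17}.

Section \ref{sec:model} describes the sampling model and fixes the notation. Section \ref{sec:dual} constructs the weight function by duality. Section \ref{sec:algo} turns it into a list. Section \ref{sec:results} contains the main theorem and the lower bounds. The proofs are gathered in the Appendix.

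\section{Mixtures with a Gaussian component of low proportion}\label{sec:model}
\subsection{Definition and examples}
We write $\gamma_\theta=\mathcal N(\theta,I_d)$, $\gamma=\gamma_0$ and $Q[f]=\int f\,dQ$. The Euclidean norm is $|\cdot|$. Throughout, $0<\lambda\le1/2$, so that $\ell\ge\log4>1$. The letters $C$ and $c$ denote positive universal constants which may change from line to line.

\begin{definition}
A $\lambda$-sample of size $n$ with mean $\theta^*$ is obtained as follows. A fixed number $n_1\ge\lambda n$ of points, the inliers, are drawn independently from $\gamma_{\theta^*}$. Then $n-n_1$ arbitrary points, which may depend on the inliers, are added. The points are presented in an arbitrary order as $X_1,\dots,X_n$.
\end{definition}

Conditionally on its labels, an i.i.d.\ sample from (\ref{eq:model}) is a $\lambda/2$-sample, except with probability $e^{-\lambda n/8}$. Replacing $\lambda$ by $\lambda/2$ changes $\ell$ by a factor of at most $3/2$. Results for $\lambda$-samples therefore apply to model (\ref{eq:model}).

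\begin{example}[Unknown covariance]
Some knowledge of the covariance is necessary. For a unit vector $u$, the density of $\mathcal N(u,I_d-uu^t/2)$ with respect to $\gamma$ is $\sqrt2\exp(t^2/2-(t-1)^2)\le\sqrt2\,e<4$, where $t=\langle u,x\rangle$. Hence $\gamma$ contains each of these Gaussians with proportion $1/4$. If such covariances were allowed, a list of accuracy $1/4$ would need a number of points exponential in $d$.
\end{example}

\subsection{Conventions and classical tools}
We count operations on real numbers. Arithmetic, comparisons, elementary functions, and draws of a standard Gaussian or uniform variable have unit cost.

For probability measures $Q,Q'$ on $\R^d$, let
\[
\|Q-Q'\|_{(k)}=\sup_p\,|Q(p>0)-Q'(p>0)|,
\]
where $p$ ranges over polynomials of degree at most $k$. This distance is invariant under invertible affine maps. Suppose that $0\le F\le b$ and that each set $\{F>t\}$ has the form $\{p>0\}$ with $\deg p\le k$. Integrating over $t$ gives
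\begin{equation}
|Q[F]-Q'[F]|\le b\,\|Q-Q'\|_{(k)} .
\label{eq:layer}
\end{equation}
We use four classical facts.
\begin{itemize}
\item[F1.] The sets $\{p>0\}$ with $\deg p\le k$ have VC dimension at most $\binom{d+k}{k}$. Hence the empirical measure $Q_N$ of $N$ independent draws from $Q$ satisfies $\|Q_N-Q\|_{(k)}^2\le C\big(\binom{d+k}{k}+\log(1/\delta)\big)/N$ with probability at least $1-\delta$ \cite{BBL}.
\item[F2.] If $F$ is $1$-Lipschitz and $Y\sim\gamma_\theta$, then $\operatorname{Var}F(Y)\le1$ and $\E e^{bF(Y)}\le e^{b\E F(Y)+b^2/2}$ for all real $b$ \cite{BLM}.
\item[F3.] A polynomial $q$ of degree at most $j$ satisfies $\|q\|_{L^4(\gamma)}\le3^{j/2}\|q\|_{L^2(\gamma)}$ \cite{OD}. By H\"older's inequality, $\|q\|_{L^2(\gamma)}\le3^{j}\|q\|_{L^1(\gamma)}$.
\item[F4.] If $v$ is uniform on the unit sphere of $\R^d$ and $|v_0|=1$, then $\mathbb P(\langle v,v_0\rangle\ge t)\le e^{-dt^2/2}$ for $0\le t<1$ \cite{Ball}.
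\end{itemize}

\section{Weighted moment matrices and the duality technique}\label{sec:dual}
\subsection{The Hellinger dual and signed measures}
Fix an integer $k\ge1$ and $\eta\in(0,1]$. Let $g$ be the vector of the $D=\binom{d+k}{k}$ Hermite polynomials of degree at most $k$, normalized so that $\gamma[gg^t]=I_D$.

Suppose for a moment that $\nu$ is a positive measure. Among the measures $w\nu$ which satisfy the linear constraints $\nu[wgg^t]\preceq\eta I_D$, we look for the closest one to $\nu$ in the Hellinger divergence $\nu[(\sqrt w-1)^2]$. For a multiplier $M\succeq0$, put
\[
s_M=g^tMg,\qquad w_M=\frac1{(1+s_M)^2},\qquad \xi_M=\frac{s_M}{1+s_M}.
\]
The minimum of $(\sqrt w-1)^2+ws_M$ is attained at $w=w_M$ and equals $\xi_M$. The dual objective is therefore $\nu[\xi_M]-\eta\operatorname{tr}M$. Its gradient is $\Omega(M)-\eta I_D$, where
\[
\Omega(M)=\nu[w_M\,gg^t].
\]
As in \cite{AB}, these formulas still make sense when $\nu$ is signed. The objective need not be concave in that case, and we use neither concavity nor strong duality. We only need a matrix $M$ with $\Omega(M)\preceq\eta I_D$ for which $w_M$ is not too small.

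\subsection{Computation of the weights}\label{subsec:weights}
Let $P$ and $S$ be finitely supported probability measures. In our application, $P$ is the empirical measure of the recentred data and $S$ is that of a simulated sample from $\gamma$. Take
\[
\nu=P-4S .
\]
Start from $M_0=I_D/(8D)$. As long as there is a unit vector $v$ with $v^t\Omega(M)v>\eta$, replace $M$ by
\begin{equation}
M+\frac{\eta}{128D^2}\,vv^t .
\label{eq:iter}
\end{equation}
Symmetric Gaussian elimination on $\eta I_D-\Omega(M)$ finds such a vector, or shows that there is none, in $O(D^3)$ operations. Let $f=w_M$ for the final matrix. This is an explicit function from $\R^d$ to $(0,1]$.

\begin{proposition}\label{prop:weights}
The iteration stops after at most $1280D^2/\eta^2$ steps. Put $\Delta=\eta/(16D)$. Suppose that $\|S-\gamma\|_{(4k)}\le\Delta$, and that $P\ge\lambda G$ for a probability measure $G$ with $\|G-\gamma_\mu\|_{(4k)}\le\Delta$. Then $\gamma[f]\ge1/4$, and every polynomial $q$ of degree at most $k$ satisfies
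\begin{equation}
\lambda\gamma_\mu[fq^2]\le4\gamma[fq^2]+2\eta\,\gamma[q^2].
\label{eq:domination}
\end{equation}
\end{proposition}
The proof is in Appendix \ref{app:weights}. Up to sampling errors, (\ref{eq:domination}) is the sum of the positivity conditions for $P-\lambda\gamma_\mu$ and for $4\gamma-P$, both weighted by $f$. It no longer involves the unknown component.

\subsection{Information carried by the weights}
Let $\mu=|\mu|u$ with $|u|=1$ and $\mu\ne0$. The density of $\lambda\gamma_\mu$ with respect to $\gamma$ is at least $8$ on the half-space $\langle u,x\rangle\ge t_0$, where
\begin{equation}
t_0=\frac{\log(8/\lambda)}{|\mu|}+\frac{|\mu|}2 .
\label{eq:t0}
\end{equation}
Inequality (\ref{eq:domination}) forces $f$ to be small there, in the following sense.

\begin{proposition}\label{prop:tail}
Let $a\ge2$, $k\ge2a^2$ and $\eta\le e^{-a^2/2}$. If a measurable function $f:\R^d\to[0,1]$ satisfies (\ref{eq:domination}) for all $q$ of degree at most $k$, then
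\[
\gamma_{au}[f]\le4\exp(at_0-a^2/2).
\]
\end{proposition}
The proof is in Appendix \ref{app:tail}.

\section{An algorithm for list estimation}\label{sec:algo}
\subsection{Recovering a direction}
Fix once and for all
\[
\beta=10^{-6},\qquad\rho=\sqrt\beta,\qquad\sigma=\sqrt{1-\beta}.
\]
Given $f$ and $a$, a \emph{probe} draws independent vectors $Y,Z_1,\dots,Z_{N_1}$ from $\gamma$, with $N_1=\lceil2de^{4a^2}/\beta\rceil$, and returns
\begin{equation}
\hat v=-\frac{\hat V}{|\hat V|},\qquad\hat V=\frac1{N_1}\sum_{j=1}^{N_1}Z_j\,f(\rho Y+\sigma Z_j).
\label{eq:probe}
\end{equation}
If $\hat V=0$, it returns any unit vector.

\begin{proposition}\label{prop:probe}
Let $a\ge25/\beta$ and $|u|=1$. Let $f:\R^d\to[0,1]$ be measurable, with
\[
\gamma[f]\ge\tfrac14,\qquad\gamma_{au}[f]\le4\exp\big(-(1-2\beta)a^2/2\big).
\]
Then $|\hat v-u|\le1/72$ with probability at least $e^{-a^2/\beta}/32$.
\end{proposition}
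The proof is in Appendix \ref{app:probe}. The probability does not depend on $d$, and $f$ needs no regularity. This is what allows us to avoid a search over a net of directions.

\subsection{Two rules for shortening a list}
The \emph{extraction rule} with fraction $p$ and radius $r$ applies to $N$ points, counted with multiplicity. As long as some remaining point has at least $pN$ remaining points within distance $2r$, it selects that point and deletes all remaining points within distance $2r$ of it.

\begin{lemma}\label{lem:extract}
The extraction rule selects at most $1/p$ points. If at least $pN$ of the given points lie within $r$ of some $\theta$, then a selected point lies within $3r$ of $\theta$.
\end{lemma}

The \emph{pruning rule} with radius $r$ applies to a list $\cL$ of at most $N$ points, and uses the data. Put $t_N=\sqrt{2\log(8N)}$ and, for $z\in\cL$,
\[
A_z=\big\{i:\ |\langle X_i-z,z'-z\rangle|\le(r+t_N)|z'-z|\ \text{ for all }z'\in\cL\big\}.
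\]
Among the points $z$ with $\#A_z\ge\lambda n/2$, the rule keeps a maximal subset whose mutual distances exceed $2(r+t_N)$.

\begin{lemma}\label{lem:prune}
The pruning rule keeps at most $2/\lambda$ points. Suppose that the empirical measure $G$ of the inliers satisfies $\|G-\gamma_{\theta^*}\|_{(2)}\le1/(4N)$, and that $\cL$ has a point within $r$ of $\theta^*$. Then a kept point lies within $3r+2t_N$ of $\theta^*$.
\end{lemma}
Both lemmas are proved in Appendix \ref{app:rules}.

\subsection{Refinement of a list}
A refinement takes a list $\cL$, a radius $R>0$ and a level $\delta\in(0,1)$. Its parameters are
\begin{gather*}
r=\min(R,\sqrt\ell),\qquad\kappa(R)=\frac{\ell^2}{r^2}=\max\Big(\ell,\frac{\ell^2}{R^2}\Big),\qquad a=\frac{25\,\ell}{\beta r},\\
k=\lceil2a^2\rceil,\qquad\eta=e^{-a^2/2},\qquad p=e^{-2a^2/\beta},\qquad N_2=\lceil4\log(3/\delta)/p\rceil .
\end{gather*}
First add to each $X_i$ an independent $\mathcal N(0,(R^2/r^2-1)I_d)$ vector, and call the result $\tilde X_i$. Then do the following for each $z\in\cL$, with fresh random draws.
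\begin{enumerate}
\item Let $P$ be the empirical measure of the points $(r/R)(\tilde X_i-z)$, and $S$ that of $n$ draws from $\gamma$. Compute $f$ as in paragraph \ref{subsec:weights}.
\item Generate $N_2$ independent points $U\hat v$, where $\hat v$ is a probe and $U$ is independent of it and uniform on $[0,r]$.
\item Apply the extraction rule to these points with fraction $p$ and radius $r/36$. Add the origin to the selected points, and map them by $x\mapsto z+(R/r)x$.
\end{enumerate}
The refined list $\cL'$ is the union of the results. The input $\cL$ may depend on the sample and on earlier random draws.

\begin{proposition}\label{prop:refine}
There are universal constants $C_1$ and $C$ with the following property. Write $\kappa=\kappa(R)$ and suppose that the data form a $\lambda$-sample with $n\ge(2+d/\kappa)^{C\kappa}\log(2/\delta)$. Then $\#\cL'\le e^{C_1\kappa}\,\#\cL$, and the refinement costs at most $n^C(1+\#\cL)$ operations. The probability that $\cL$ has a point within $R$ of $\theta^*$ while $\cL'$ has none within $R/12$ is at most $\delta$.
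\end{proposition}
The proof is in Appendix \ref{app:refine}.

\subsection{The complete algorithm}\label{subsec:complete}
Put $N=\lceil(2/\lambda)e^{C_1\ell}\rceil$ and $R_0=8t_N$. Since $2/\lambda=e^\ell$, we have $\sqrt\ell\le R_0\le C\sqrt\ell$.
\begin{itemize}
\item[S1.] Apply the extraction rule to $X_1,\dots,X_n$ with fraction $\lambda/2$ and radius $2\sqrt d$. Set $R=6\sqrt d$.
\item[S2.] While $R>R_0$: refine the list at radius $R$, prune it with radius $R/12$, and divide $R$ by $2$.
\item[S3.] Set $R=R_0$. While $R>\eps$: refine the list at radius $R$ and divide $R$ by $12$.
\end{itemize}
The sequence of radii is deterministic, and so is the number $J$ of refinements. For a target level $\delta$, each refinement is run at level $\delta/(2J)$.

\section{Properties of the list estimator}\label{sec:results}
\subsection{Accuracy, size and complexity}
\begin{theorem}\label{thm:main}
There is a universal constant $C$ with the following property. Let $d\ge1$, $0<\lambda\le1/2$, $0<\eps\le\sqrt\ell$ and $\delta\in(0,1)$, and let $m$ be given by (\ref{eq:m}). Run the algorithm of paragraph \ref{subsec:complete} on a $\lambda$-sample with any mean $\theta^*\in\R^d$ and size
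\[
n\ge(2+d/m)^{Cm}\log(2/\delta).
\]
It performs at most $n^C$ operations and returns at most $e^{Cm}$ points. With probability at least $1-\delta$, one of them lies within $\eps$ of $\theta^*$.
\end{theorem}
The proof is in Appendix \ref{app:main}.

\begin{remark}
The size of the list depends on neither $d$ nor $\delta$. If the sample contains several Gaussian groups, each of proportion at least $\lambda$, a union bound shows that the same list approximates all their means with probability at least $1-\delta/\lambda$. No separation between the groups is needed.
\end{remark}

A few verified observations reduce a list to a single estimate. This use of lists comes from \cite{CSV,CCKL}. Theorem \ref{thm:main} improves its computational cost.

\begin{corollary}\label{cor:verified}
In the setting of Theorem \ref{thm:main}, suppose that we also have $n_0\ge2(Cm+\log(1/\delta))/\eps^2$ independent observations known to come from $\gamma_{\theta^*}$, and independent of the sample. With probability at least $1-2\delta$, the point of the list closest to their average lies within $3\eps$ of $\theta^*$.
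\end{corollary}
\begin{proof}
Let $\bar Y$ be the average. Let $z^*$ and $z$ be points of the list with $|z^*-\theta^*|\le\eps$ and $|z-\theta^*|>3\eps$. Then $|z-\theta^*|^2-|z^*-\theta^*|^2>2\eps|z-z^*|$, and so
\[
|\bar Y-z|^2-|\bar Y-z^*|^2>2\eps|z-z^*|-2\langle\bar Y-\theta^*,z-z^*\rangle .
\]
The right-hand side is negative with probability at most $e^{-n_0\eps^2/2}$. A union bound over $z$ concludes.
\end{proof}

\subsection{Lower bounds}
A statistical query algorithm with tolerance $\tau$ \cite{Kearns} does not see the observations. It adaptively submits functions $\phi:\R^d\to[-1,1]$, and receives for each of them a number within $\tau$ of $P_T[\phi]$. It must succeed whichever admissible answers it receives.

\begin{theorem}\label{thm:lower}
Let $0<\lambda\le1/2$, $0<\eps\le\sqrt\ell/200$ and $d\ge m$. Consider a procedure which, for every distribution of the form (\ref{eq:model}), returns at most $L$ points, one of which lies within $\eps$ of $\theta^*$ with probability at least $2/3$.
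\begin{enumerate}
\item Whatever the number of observations, $L\ge e^{cm}$.
\item If the procedure makes at most $N_q$ statistical queries with tolerance $\tau$, and if $L\le e^{d/3}/3$, then
\[
N_q/\tau^2\ge\tfrac13(2+d/m)^{cm}.
\]
\end{enumerate}
\end{theorem}
The proof is in Appendix \ref{app:lower}. The first part says that the list size found in \cite{CCKL} cannot be improved. We include it for completeness and claim no novelty for it. In the second part, $N_q$ plays the role of the running time and $\tau^{-2}$ that of the sample size. This part concerns statistical query algorithms only.

\section{Conclusions}
We have shown that the mean of a Gaussian component of low proportion can be located to any accuracy, with a list whose logarithmic size has the optimal order, using $(2+d/m)^{O(m)}$ observations and operations. The doubly exponential term in (\ref{eq:old}) is therefore unnecessary, and the remaining cost matches a statistical query lower bound up to the constant in the exponent. The data enter each refinement only through the weighted moment matrix of a signed measure. We made no attempt to optimize the universal constants, which are very large, so the result concerns complexity and we make no claim about numerical performance.

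\section{Appendix: Proofs}
\subsection{Proof of Proposition \ref{prop:weights}}\label{app:weights}
\begin{proof}
All iterates satisfy $M\succeq M_0$, so $s_M\ge|g|^2/(8D)$. Hence, for every unit vector $v$,
\begin{equation}
w_M\langle v,g\rangle^2\le2D,\qquad\frac{\langle v,g\rangle^4}{(1+s_M)^3}\le64D^2 .
\label{eq:bounded}
\end{equation}
Consider one step, and let $F(t)=\nu[\xi_{M+tvv^t}]$ for $t\ge0$. We have $F'(0)=v^t\Omega(M)v>\eta$. Since $\nu\le P$, (\ref{eq:bounded}) gives
\[
F''(t)=-2\,\nu\Big[\frac{\langle v,g\rangle^4}{(1+s_{M+tvv^t})^3}\Big]\ge-128D^2 .
\]
With $t=\eta/(128D^2)$, the step (\ref{eq:iter}) increases $\nu[\xi_M]$ by at least $\eta t-64D^2t^2=\eta^2/(256D^2)$. As $-4\le\nu[\xi_M]\le1$, there are at most $1280D^2/\eta^2$ steps.

Let now $M$ be the final matrix. From $\nu[\xi_M]\ge\nu[\xi_{M_0}]$ we obtain $4S[\xi_M]\le1+4S[\xi_{M_0}]$. The set $\{\xi_M>t\}$ equals $\{s_M-t(1+s_M)>0\}$, so (\ref{eq:layer}) applies to $\xi_M$ with $b=1$, and likewise to $\xi_{M_0}$. Moreover $\gamma[\xi_{M_0}]\le\gamma[|g|^2]/(8D)=1/8$. Therefore
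\[
\gamma[\xi_M]\le\tfrac14+\tfrac18+2\Delta\le\tfrac12 .
\]
By Jensen's inequality, $\gamma[f]=\gamma[(1-\xi_M)^2]\ge1/4$.

For (\ref{eq:domination}), we may assume by homogeneity that $q=\langle v,g\rangle$ with $|v|=1$, that is $\gamma[q^2]=1$. The function $fq^2$ is bounded by $2D$. The set $\{fq^2>t\}$ equals $\{q^2-t(1+s_M)^2>0\}$, which is defined by a polynomial of degree at most $4k$. We use in turn (\ref{eq:layer}), the inequality $\lambda G\le P$, the stopping rule, and (\ref{eq:layer}) again:
\[
\lambda\gamma_\mu[fq^2]\le P[fq^2]+2D\Delta\le4S[fq^2]+\eta+2D\Delta\le4\gamma[fq^2]+\eta+10D\Delta .
\]
Since $10D\Delta\le\eta$, this proves the claim.
\end{proof}

\subsection{Proof of Proposition \ref{prop:tail}}\label{app:tail}
\begin{proof}
Let $\gamma^{(1)}$ be the standard Gaussian measure on $\R$, and write $\|\cdot\|_1,\|\cdot\|_2$ for the corresponding norms. Let $\omega$ be the image of the measure $f\,d\gamma$ under $x\mapsto\langle u,x\rangle$. Then $0\le\omega\le\gamma^{(1)}$.

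Let $q$ be a polynomial in one variable of degree at most $k$. Applying (\ref{eq:domination}) to $q(\langle u,x\rangle)$ gives
\[
\int\big(\lambda e^{|\mu|t-|\mu|^2/2}-4\big)q(t)^2\,d\omega(t)\le2\eta\|q\|_2^2 .
\]
The factor in parentheses is at least $4$ for $t\ge t_0$, and at least $-4$ everywhere. Hence
\begin{equation}
\int_{t\ge t_0}q^2\,d\omega\le\int_{t<t_0}q^2\,d\omega+\frac\eta2\|q\|_2^2 .
\label{eq:split}
\end{equation}

Put $b=a/2$, and take for $q$ the orthogonal projection of $e^{bt}$ onto the polynomials of degree at most $k$. The Hermite component of degree $j$ of $e^{bt}$ has squared norm $e^{b^2}b^{2j}/j!$. Thus $\|q\|_2^2\le\|e^{bt}\|_2^2=e^{a^2/2}$, and
\[
\|e^{bt}-q\|_2^2\le e^{b^2-k}\sum_{j\ge0}\frac{(eb^2)^j}{j!}=e^{(1+e)b^2-k}\le e^{a^2-k}\le e^{-a^2}.
\]
By the Cauchy--Schwarz inequality,
\[
\|e^{at}-q^2\|_1\le\|e^{bt}-q\|_2\,\|e^{bt}+q\|_2\le2e^{-a^2/4}\le1 .
\]
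Since $\omega\le\gamma^{(1)}$, replacing $q^2$ by $e^{at}$ in the two integrals of (\ref{eq:split}) costs at most $1$ in total. The last term of (\ref{eq:split}) is at most $1/2$. As $\omega$ has mass at most one and $t_0>0$, we get
\[
\int e^{at}\,d\omega\le2\int_{t<t_0}e^{at}\,d\omega+2\le4e^{at_0}.
\]
It remains to note that $\gamma_{au}[f]=e^{-a^2/2}\int e^{at}\,d\omega$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:probe}}\label{app:probe}
\begin{proof}
With $Z\sim\gamma$, define
\[
h(y)=\E f(\rho y+\sigma Z),\qquad V(y)=\E\big[Zf(\rho y+\sigma Z)\big],\qquad\Psi(y)=\sqrt{1+2\log(1/h(y))}.
\]
The function $h$ is smooth, $0<h\le1$, and $\nabla h=(\rho/\sigma)V$. Hence $\Psi$ is smooth, $\Psi\ge1$, and
\[
\nabla\Psi=\frac\rho\sigma\,W,\qquad\text{where } W=-\frac V{h\Psi}.
\]

\emph{Step 1: $|W|\le1$.} Fix $y$ and a unit vector $v$. Jensen's inequality for the probability measure $h(y)^{-1}f(\rho y+\sigma z)\,d\gamma(z)$, together with $f\le1$, gives
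\[
\exp\big(\Psi\langle V,v\rangle/h\big)\le h^{-1}\,\E e^{\Psi\langle Z,v\rangle}=h^{-1}e^{\Psi^2/2}\le e^{\Psi^2},
\]
where $h,V,\Psi$ are evaluated at $y$. Thus $\langle V,v\rangle\le h\Psi$, which proves the claim. In particular $\Psi$ is Lipschitz with constant $\rho/\sigma\le1$. By F2, its variance under any $\gamma_\theta$ is at most one.

\emph{Step 2: $\Psi$ grows along $u$ at almost the maximal speed.} Let $Y\sim\gamma$ and $T=a/\rho$. We have $\E h(Y)=\gamma[f]\ge1/4$ and $h\le1$, so $h(Y)\ge1/8$ with probability at least $1/8$. On this event $\Psi(Y)\le2.3$. The variance bound then gives
\begin{equation}
\E\Psi(Y)\le2.3+\sqrt8\le6 .
\label{eq:start}
\end{equation}
On the other hand, $\E h(Y+Tu)=\gamma_{au}[f]$. By Markov's inequality, $h(Y+Tu)\le8e^{-(1-2\beta)a^2/2}$ with probability at least $1/2$. On this event,
\[
\Psi(Y+Tu)^2\ge(1-2\beta)a^2-4\ge(1-3\beta)^2a^2 .
\]
The variance bound gives $\E\Psi(Y+Tu)\ge(1-3\beta)a-\sqrt2$. Since $\beta a\ge25$, it follows that
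\[
\frac\rho\sigma\int_0^T\E\langle W(Y+tu),u\rangle\,dt=\E\Psi(Y+Tu)-\E\Psi(Y)\ge(1-4\beta)a .
\]
As $\rho T=a$, there is $t\in[0,T]$ such that
\begin{equation}
\E\langle W(Y+tu),u\rangle\ge\sigma(1-4\beta)\ge1-5\beta .
\label{eq:aligned}
\end{equation}

\emph{Step 3: a set of favourable points.} Let
\[
A=\big\{y:\ |W(y)-u|^2\le20\beta,\ \ \Psi(y)\le2a\big\}.
\]
By Step 1, $|W-u|^2\le2(1-\langle W,u\rangle)$. By (\ref{eq:aligned}) and Markov's inequality, $Y+tu$ satisfies the first condition with probability at least $1/2$. By (\ref{eq:start}), $\Psi(Y)\le24$ with probability at least $3/4$, and in that case $\Psi(Y+tu)\le24+a/\sigma\le2a$. Therefore $\gamma_{tu}(A)\ge1/4$. The Cauchy--Schwarz inequality gives $\gamma_{tu}(A)^2\le\gamma(A)\,e^{t^2}$. Since $t^2\le a^2/\beta$, we obtain
\[
\gamma(A)\ge e^{-a^2/\beta}/16 .
\]

\emph{Step 4: the simulation error.} Condition on $Y=y\in A$ in (\ref{eq:probe}). Then $h\Psi\ge h=e^{(1-\Psi^2)/2}\ge e^{-2a^2}$. The vector $\hat V$ has mean $V(y)$, and
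\[
\E|\hat V-V(y)|^2\le d/N_1\le\beta e^{-4a^2}/2 .
\]
With probability at least $1/2$, we thus have $|\hat V-V(y)|\le\sqrt\beta\,e^{-2a^2}$. The vector $x=-\hat V/(h\Psi)$ then satisfies $|x-u|\le\sqrt{20\beta}+\sqrt\beta\le6\sqrt\beta$. Finally, $\hat v=x/|x|$, so that
\[
|\hat v-u|\le\big|1-|x|\big|+|x-u|\le2|x-u|\le12\sqrt\beta<1/72 .
\]
Multiplying the probabilities of Steps 3 and 4 ends the proof.
\end{proof}

\subsection{Proof of Lemmas \ref{lem:extract} and \ref{lem:prune}}\label{app:rules}
\begin{proof}[Proof of Lemma \ref{lem:extract}]
Each selection deletes at least $pN$ points, so there are at most $1/p$ selections. The points within $r$ of $\theta$ are at mutual distances at most $2r$. The rule cannot stop while all of them remain. One of them is therefore deleted, and the point selected at that moment lies within $3r$ of $\theta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:prune}]
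If $i\in A_z\cap A_{z'}$, then
\[
|z'-z|^2=\langle X_i-z,z'-z\rangle-\langle X_i-z',z'-z\rangle\le2(r+t_N)|z'-z| .
\]
The sets $A_z$ of the kept points are thus disjoint, and there are at most $2/\lambda$ of them.

Let $z^*\in\cL$ lie within $r$ of $\theta^*$. For every unit vector $v$, the fraction of inliers with $\langle X_i-\theta^*,v\rangle^2>t_N^2$ is at most $2e^{-t_N^2/2}+1/(4N)=1/(2N)$. Apply this to the at most $N$ directions of the vectors $z'-z^*$. At least half of the inliers satisfy $|\langle X_i-\theta^*,v\rangle|\le t_N$ in all these directions, and hence belong to $A_{z^*}$. So $\#A_{z^*}\ge\lambda n/2$. By maximality, a kept point lies within $2(r+t_N)$ of $z^*$, and therefore within $3r+2t_N$ of $\theta^*$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:refine}}\label{app:refine}
\begin{proof}
We have $a^2=(25/\beta)^2\kappa$ and $\kappa\ge\ell>1$. Hence $a\ge25/\beta$, $\kappa\le k\le C\kappa$, and the numbers $1/\lambda$, $1/\eta$ and $1/p$ are at most $e^{C\kappa}$. Moreover,
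\[
d\le D\le\big(e(1+d/k)\big)^k\le(2+d/\kappa)^{C\kappa},\qquad\binom{d+4k}{4k}\le D^4 .
\]
By Lemma \ref{lem:extract}, each point of $\cL$ produces at most $1+1/p\le e^{C_1\kappa}$ points. The numbers $D$, $N_1$, $N_2$ and the number of steps in Proposition \ref{prop:weights} are all bounded by a fixed power of $n$. This proves the statements on size and cost, which hold for all data and all random draws.

After the addition of noise, the inliers are independent with distribution $\mathcal N(\theta^*,(R/r)^2I_d)$. By F1 and the assumption on $n$, their empirical measure is within $\Delta=\eta/(16D)$ of this distribution for $\|\cdot\|_{(4k)}$, except with probability $\delta/3$. This event does not involve $\cL$.

Let $z$ be the first point of $\cL$ within $R$ of $\theta^*$, if there is one. Put $\mu=(r/R)(\theta^*-z)$, so that $|\mu|\le r$. If $|\mu|\le r/12$, then $z$ is within $R/12$ of $\theta^*$, and it belongs to $\cL'$. Suppose therefore that $r/12<|\mu|\le r$, and let $u=\mu/|\mu|$.

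Let $G$ be the empirical measure of the inliers among the points $(r/R)(\tilde X_i-z)$. Then $P\ge\lambda G$. On the preceding event, $\|G-\gamma_\mu\|_{(4k)}\le\Delta$ by affine invariance. By F1, the measure $S$ drawn for $z$ satisfies $\|S-\gamma\|_{(4k)}\le\Delta$, except with probability $\delta/3$. On these two events, Propositions \ref{prop:weights} and \ref{prop:tail} apply. Since $\log(8/\lambda)\le2\ell$ and $r^2\le\ell$, the number (\ref{eq:t0}) satisfies
\[
t_0\le\frac{24\ell}r+\frac r2\le\frac{25\ell}r=\beta a .
\]
So $f$ and $u$ satisfy the assumptions of Proposition \ref{prop:probe}.

We have $\big|U-|\mu|\big|\le r/72$ with probability at least $1/72$. If in addition $|\hat v-u|\le1/72$, then $|U\hat v-\mu|\le r/36$. Conditionally on $f$ and $\mu$, each of the $N_2$ generated points therefore lies within $r/36$ of $\mu$, independently, with probability at least
\[
\frac{e^{-a^2/\beta}}{32\cdot72}\ge2p .
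\]
By Chernoff's bound, at least $pN_2$ of them do so, except with probability $e^{-pN_2/4}\le\delta/3$. By Lemma \ref{lem:extract}, a selected point then lies within $r/12$ of $\mu$. Its image in $\cL'$ lies within $R/12$ of $\theta^*$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{app:main}
\begin{proof}
The assumption $\eps\le\sqrt\ell$ gives $m\ge\ell$. Every refinement is run at a radius $R>\eps$, so that $\kappa(R)\le m$. The function $x\mapsto(2+d/x)^x$ is increasing, and $(2+d/m)^m\ge\max(d,2^m)$. Also $J\le C\log(2+d+m)$. Hence, if the constant of the theorem is large enough, Proposition \ref{prop:refine} applies to every refinement at level $\delta/(2J)$. For the same reason, and because $N\le e^{C\ell}$, F1 shows that the empirical measure $G$ of the inliers satisfies
\begin{equation}
\|G-\gamma_{\theta^*}\|_{(2)}\le1/(4N)
\label{eq:quadrics}
\end{equation}
except with probability $\delta/2$.

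\emph{Size and cost.} The list has at most $2/\lambda$ points after S1. In S2 we have $R>\sqrt\ell$, so $\kappa(R)=\ell$. Each refinement there produces at most $N$ points, and pruning brings the size back to at most $2/\lambda$. In S3, the radii $R_i=12^{-i}R_0$ which are used all exceed $\eps$. Since $R_0\le C\sqrt\ell$, only a bounded number of them exceed $\sqrt\ell$. Hence
\[
\sum_i\kappa(R_i)\le C\ell+\ell^2\sum_iR_i^{-2}\le C\ell+2m\le Cm .
\]
The list therefore never has more than $e^{Cm}$ points. The total cost is at most $n^C$, by Proposition \ref{prop:refine}.

\emph{Accuracy.} With probability at least $1-\delta$, (\ref{eq:quadrics}) holds and none of the $J$ exceptional events of Proposition \ref{prop:refine} occurs. We check that, in this case, the list always has a point within the current radius $R$ of $\theta^*$.

Markov's inequality gives $\gamma(|x|^2>4d)\le1/4$. By (\ref{eq:quadrics}), at least $\lambda n/2$ observations lie within $2\sqrt d$ of $\theta^*$. Lemma \ref{lem:extract} then gives the claim after S1.

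In one pass of S2, the refinement yields a point within $R/12$ of $\theta^*$. By Lemma \ref{lem:prune}, pruning keeps a point within $R/4+2t_N$. This is at most $R/2$ because $R>8t_N$.

At the end of S2 we have $R\le R_0$, so the claim remains true when $R$ is set to $R_0$. Each pass of S3 preserves it by Proposition \ref{prop:refine}. The algorithm stops with $R\le\eps$, which proves the theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}\label{app:lower}
\begin{proof}
Put $b=4\eps$ and $t_1=\log(1/\lambda)/(2b)$, so that $e^{bt_1}=\lambda^{-1/2}$. Since $\ell/2\le\log(1/\lambda)\le\ell$ and $\eps\le\sqrt\ell/200$, we have
\[
m\ge40000,\qquad m/256\le t_1^2\le m/64,\qquad t_1\ge7,\qquad b\le t_1/8 .
\]
We will use the following observation twice. Let $v$ be uniform on the unit sphere of a subspace of dimension $d'$, and let $z\in\R^d$ be fixed. The unit vectors $v$ with $|bv-z|\le\eps$ form a set of diameter at most $1/2$. This set is contained in a cap $\{\langle v,v_0\rangle\ge7/8\}$, so F4 gives
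\begin{equation}
\mathbb P(|bv-z|\le\eps)\le e^{-d'/3}.
\label{eq:cap}
\end{equation}

\emph{First part.} Let $d'=\lfloor t_1^2\rfloor\le d$, and let $K$ be the sphere of radius $b$ in the span of the first $d'$ coordinates. With $Z$ standard Gaussian in $\R^{d'}$, F2 gives
\[
\gamma\Big[\sup_{\theta\in K}\frac{d\gamma_\theta}{d\gamma}\Big]=e^{-b^2/2}\,\E e^{b|Z|}\le e^{b\sqrt{d'}}\le\frac1\lambda .
\]
There is thus one probability measure $P_T$ with $P_T\ge\lambda\gamma_\theta$ for all $\theta\in K$. It has the form (\ref{eq:model}) with each of these means. Averaging the success probability over $\theta\in K$ and using (\ref{eq:cap}), we find $2/3\le Le^{-d'/3}$. Hence $L\ge e^{cm}$.

\emph{Second part.} We use the notation $\gamma^{(1)}$, $\|\cdot\|_1$, $\|\cdot\|_2$ of Appendix \ref{app:tail}. Let $F(t)=\lambda e^{bt-b^2/2}\mathbf 1_{\{t>t_1\}}$. Then
\[
\|F\|_2^2=\lambda^2e^{b^2}\,\mathbb P\big(\mathcal N(2b,1)>t_1\big)\le\tfrac14e^{b^2-(t_1-2b)^2/2}\le\tfrac14e^{-t_1^2/4}.
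\]
Let $j=\lfloor t_1^2/10\rfloor$. By F3 and $t_1\ge7$, every polynomial $q$ of degree at most $j$ satisfies
\[
|\gamma^{(1)}[Fq]|\le\tfrac12e^{-t_1^2/8}\,3^j\|q\|_1\le\tfrac14\|q\|_1 .
\]
By the Hahn--Banach theorem, there is a function $\chi$ with $|\chi|\le1/4$ such that $\gamma^{(1)}[\chi q]=\gamma^{(1)}[Fq]$ for all these $q$. The function $B=F-\chi$ is orthogonal to the polynomials of degree at most $j$, and $\|B\|_2\le1$. Since $\lambda e^{bt}\le\sqrt\lambda<3/4$ for $t\le t_1$, we have
\[
1+B(t)\ge\tfrac34+F(t)\ge\lambda e^{bt-b^2/2}\qquad\text{for all }t .
\]
For a unit vector $v\in\R^d$, put $B_v(x)=B(\langle v,x\rangle)$ and $dP_v=(1+B_v)\,d\gamma$. Then $P_v$ is a probability measure with $P_v\ge\lambda\gamma_{bv}$. It has the form (\ref{eq:model}) with $\theta^*=bv$.

Let $(b_i)$ be the coefficients of $B$ in the orthonormal Hermite basis. Mehler's formula gives $\gamma[B_vB_{v'}]=\sum_{i>j}b_i^2\langle v,v'\rangle^i$, whose modulus is at most $|\langle v,v'\rangle|^{j+1}$. Let $v,v'$ be independent and uniform on the sphere. The operator $\E[B_v\otimes B_v]$ on $L^2(\gamma)$ has squared Hilbert--Schmidt norm
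\[
\E\,\gamma[B_vB_{v'}]^2\le\E\langle v,v'\rangle^{2j+2}=\prod_{i=0}^{j}\frac{2i+1}{d+2i}\le\Big(\frac{2j+2}d\Big)^{j+1}.
\]
The operator norm is at most the Hilbert--Schmidt norm. Hence every query $\phi$ satisfies
\[
\E\big(P_v[\phi]-\gamma[\phi]\big)^2\le\zeta,\qquad\text{where }\zeta=\Big(\frac{2j+2}d\Big)^{(j+1)/2}.
\]

Under $P_v$, answer each query by $\gamma[\phi]$ if this is admissible, and by $P_v[\phi]$ otherwise. Compare this run with the run which uses the same internal randomness and always receives $\gamma[\phi]$. The queries and the list of the second run are independent of $v$. By Markov's inequality, the two runs differ with probability at most $N_q\zeta/\tau^2$. With (\ref{eq:cap}), we obtain
\[
\tfrac23\le N_q\zeta/\tau^2+Le^{-d/3}.
\]
So $N_q/\tau^2\ge1/(3\zeta)$. Finally, $m/2560\le j+1\le m/4$ and $d\ge m$, which give
\[
1/\zeta\ge(2d/m)^{m/5120}\ge(2+d/m)^{m/10240}.\qedhere
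\]
\end{proof}

\end{document}
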